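# Steiner Point Removal with Polylogarithmic Dependence on the Excluded Minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Steiner Point Removal (SPR) problem, a weighted graph with $k$ terminals must be compressed into a minor on the terminals alone, with small distortion of the terminal distances. For graphs that exclude $K_r$ as a minor, the known bounds on the distortion are $2^{O(r\log r)}$ and $O(\log k)$. The known lower bound is only about $\sqrt{\log r}$.

We show that distortion $(\log r+\log\log k)^{O(1)}$ is always attainable. Hence for $\log k\le r\le k$ the worst-case distortion is $(\log r)^{\Theta(1)}$. For graphs of treewidth or genus polylogarithmic in $k$, the distortion drops from $O(\log k)$ to $(\log\log k)^{O(1)}$. For graphs of pathwidth $p$ we obtain $(\log p)^{O(1)}$, with no dependence on $k$. All the results follow from a new construction of shortcut partitions, in which clusters grow on the schedule of a binary counter.

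## 1 Introduction

A *vertex sparsifier* replaces a large graph by a small one that retains some information about a set of $k$ *terminals*. When that information is the terminal metric, it is natural to ask that the small graph be a minor of the large one, since it then stays in every minor-closed family containing the input. Cheung, Goranci and Henzinger [CGH16] studied how the distortion of such a minor trades off against its number of non-terminals. The most demanding case, with no non-terminals, is the *Steiner Point Removal (SPR) problem* of Gupta [Gup01].

For general graphs, a sequence of works [KKN15, Che18, Fil19] brought the distortion of SPR down to $O(\log k)$. Chen and Tan [CT24] proved a lower bound of $\Omega(\sqrt{\log k/\log\log k})$, which was improved in [CCCZ26].

For graphs excluding a fixed minor, Englert et al. [EGK+14] showed that a *random* minor achieves constant distortion in expectation. Whether a single minor can do the same was left open in [CGH16]. Chang et al. [CCL+24] answered this positively, with distortion $2^{O(r\log r)}$ for $K_r$-minor-free graphs.

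Quantitatively, the two guarantees are far apart. Together with the padded decompositions of Conroy and Filtser [CF25], the random minor of [EGK+14] has expected distortion $O(\log r\log\log r)$. The bound for a single minor is doubly exponentially larger, and it is weaker than $O(\log k)$ once $r$ reaches $\log\log k$. In this paper we ask whether a single minor can also have distortion polylogarithmic in $r$. We show that it can, up to a power of $\log\log k$.

### Further Related Work

On trees the optimal distortion is $8$ [Gup01, CXKR06]. Constant distortion was obtained for outerplanar graphs in [BG08] and for series-parallel graphs in [HL22]. Filtser [Fil20] reduced SPR to a single-scale clustering problem, and derived distortion polynomial in the pathwidth. The *shortcut partitions* of [CCL+24] relax his clustering requirement. These two papers are the closest to ours.

When non-terminals are allowed, $O(k^4)$ of them suffice to preserve distances exactly [KNZ14]. For minor-free graphs, a near-linear number suffices for distortion $1+\varepsilon$ [CC25].

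### Our Contributions

Throughout, $k\ge4$, $r\ge 4$ and $p\ge2$. All constants hidden by asymptotic notation are absolute.

**Theorem 1.1.** *Every $K_r$-minor-free graph with $k$ terminals has a minor on the terminals alone with distortion*
$$O\big((\log r+\log\log k)^{12}(\log\log k)^{8}\big).$$

**Theorem 1.2.** *Every graph of pathwidth at most $p$, with any number of terminals, has a minor on the terminals alone with distortion $O(\log^{20}p)$.*

Theorem 1.1 covers graphs of treewidth $p$, with $r=p+2$, and graphs of genus $g$, with $r=O(\sqrt g)$. The table compares our bounds with earlier ones. The lower bounds follow from [CT24]; see Corollary 5.4.

| Graph | Earlier upper bound | This paper | Lower bound |
|---|---|---|---|
| $K_r$-minor-free | $\min\{2^{O(r\log r)},O(\log k)\}$ | $(\log r+\log\log k)^{O(1)}$ | $\widetilde\Omega(\sqrt{\log r})$ |
| Treewidth $p$ | $\min\{2^{O(p\log p)},O(\log k)\}$ | $(\log p+\log\log k)^{O(1)}$ | $\widetilde\Omega(\sqrt{\log p})$ |
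| Pathwidth $p$ | $\min\{p^{O(1)},O(\log k)\}$ | $(\log p)^{O(1)}$ | $\widetilde\Omega(\sqrt{\log p})$ |

The bound of Theorem 1.1 is $o(\log k)$ whenever $\log r\le(\log k)^{1/13}$. We do not remove the dependence on $k$ from that theorem, so for constant $r$ the bound of [CCL+24] remains better.

Our main task is to partition a graph into connected clusters of small diameter, so that nearby vertices are few hops apart in the cluster graph. We first arrange the graph in $J$ layers, such that each vertex sees few pieces of a layer once the earlier layers are removed. For minor-free graphs, $J=O(\log n)$ layers suffice.

If we clustered one layer at a time, a short path could be cut by every layer, and we would lose a factor of at least $J$. Instead we let old clusters grow again, on the binary-counter schedule of Bentley and Saxe [BS80]. Each cluster then grows only $O(\log J)$ times. On the other hand, the part of a short path next to a cluster is swallowed the next time that cluster grows. As a result, only $O(\log J)$ rounds matter for any one path.

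It remains to keep nearby clusters close in hops. We join them by paths, which we divide among the clusters using exponential shifts [MPX13]. As in [GKL03], the Lovász Local Lemma makes the cost depend on a local count instead of on $n$. Each new path creates new nearby pairs, and the key step is to show that the resulting cascade of repairs is short.

## 2 Preliminaries

Let $G=(V,E,\ell)$ be an undirected graph with positive edge lengths. For $U\subseteq V$, let $d_U$ denote distance in $G[U]$. The *interior* of a path consists of all its vertices except the two ends. Logarithms are to base $2$.

**Definition 2.1.** Given terminals $T\subseteq V$, an $(\alpha,y)$*-distance approximating minor* (abbr. $(\alpha,y)$-DAM) of $G$ is an edge-weighted minor $H$ of $G$ that contains $T$, has at most $y$ other vertices, and satisfies $d_G(s,s')\le d_H(s,s')\le\alpha\, d_G(s,s')$ for all $s,s'\in T$.

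Thus SPR asks for an $(\alpha,0)$-DAM.

**Lemma 2.2 ([KNZ14]).** *Every graph with $k$ terminals has a $(1,O(k^4))$-DAM.*

A *cluster* is a vertex set that induces a connected subgraph. Given disjoint clusters, the *cluster graph* joins two of them if some edge of $G$ does. We write $\mathrm{hop}(K,K')$ for distance in the cluster graph. We use the following variant of the partitions of [CCL+24].

**Definition 2.3.** A $(D,h)$*-shortcut partition at scale* $\Delta$ is a partition of $V$ into clusters such that:

1. each cluster induces a subgraph of diameter at most $D\Delta$;
2. if $d_G(u,v)\le\Delta$, there is a sequence of at most $h$ clusters, the first containing $u$ and the last containing $v$, in which consecutive clusters are joined by an edge of length at most $\Delta$.

**Shifted Voronoi diagrams.** Consider a finite set of *sources* in a graph with distance $d$. Each source $\sigma$ has a location $z_\sigma$ and a *shift* $\delta_\sigma\ge0$. Several sources may share a location.

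The *score* of $\sigma$ at a vertex $v$ is $\delta_\sigma-d(z_\sigma,v)$. The *winner* of $v$ is the source of highest score, with ties broken by a fixed order. The *deficit* $\mathrm{def}_\sigma(v)$ is the winner's score at $v$ minus that of $\sigma$. We use these notions only in components that contain a source. The next two lemmas are standard (see [MPX13, Fil20]), and are proved in Appendix A.

**Lemma 2.4.** *Let $\sigma'$ be any source.*

*(a) For all $u,v$, we have $\mathrm{def}_{\sigma'}(v)\le \mathrm{def}_{\sigma'}(u)+2d(u,v)$.*

*(b) If $\sigma$ wins $v$ and $u$ lies on a shortest path from $z_\sigma$ to $v$, then $\sigma$ wins $u$, and $\mathrm{def}_{\sigma'}(v)\le\mathrm{def}_{\sigma'}(u)$.*

**Lemma 2.5.** *Let the shifts be independent exponential variables of mean $B$. For every vertex $v$ and integer $j\ge1$, the probability that more than $j$ sources have deficit at most $B$ at $v$ is at most $e^{-j/3}$.*

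We also use the symmetric Lovász Local Lemma [AS16]. Suppose each of finitely many events has probability at most $\pi$, and is mutually independent of all but at most $d$ others. If $e\pi(d+1)\le1$, then with positive probability none of them occurs.

## 3 Layerings for Minor-Free Graphs and Graphs of Bounded Pathwidth

The following property is all that our clustering algorithm needs.

**Definition 3.1.** A graph is $(J,N)$*-layered* if for every $\rho\ge1$ there are

- a partition of its vertices into *atoms*, each inducing a connected subgraph of diameter at most $1$, and
- families $X_1,\dots,X_J$ of atoms, not necessarily disjoint, that together contain every atom,

with the following property. For every $t$ and every vertex $v$, at most $N\rho$ atoms of $X_t$ can be reached from $v$ by paths of length at most $\rho$ that avoid all atoms of $X_1\cup\dots\cup X_{t-1}$.

We state two theorems and then prove them.

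**Theorem 3.2.** *Every $K_r$-minor-free graph with at most $n$ vertices, where $n\ge4$, is $(\lfloor\log n\rfloor+1,\ O(r^2\log^2n))$-layered.*

**Theorem 3.3.** *Every graph of pathwidth at most $p$ is $(p+1,4)$-layered.*

### 3.1 Proof of Theorem 3.2

The atoms come from the strong sparse partitions of [Fil20]. We include the short proof.

**Lemma 3.4.** *Every graph with at most $n$ vertices has a partition into atoms such that every path of length at most $\rho$, where $\rho\ge1$, meets $O(\rho\log^2n)$ atoms.*

*Proof.* Place a source at every vertex, with an exponential shift of mean $B=1/(6\ln n)$, and let $j=\lceil 6\ln n\rceil$. A given shift exceeds $1/2$ with probability $n^{-3}$. By Lemma 2.5 and a union bound, we can fix shifts of at most $1/2$ such that, at every vertex, at most $j$ sources have deficit at most $B$.

Let the atoms be the non-empty sets of vertices with a common winner. Every vertex is within distance $1/2$ of the location of its winner. By Lemma 2.4(b), each atom therefore induces a connected subgraph of diameter at most $1$.

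By Lemma 2.4(a), a ball of radius $B/2$ meets at most $j$ atoms. A path of length at most $\rho$ is covered by $2\rho/B+1$ such balls. ∎

Next we recall the bound on the strong colouring numbers of minor-free graphs. In the following two lemmas, graphs are unweighted.

**Lemma 3.5 ([HOQ+17]).** *Let $H$ be $K_r$-minor-free and let $b\ge1$ be an integer. Then $V(H)$ has a linear order such that $|S(v)|\le\binom{r-1}{2}(2b+1)$ for every $v$. Here $S(v)$ consists of $v$ and all $w<v$ that are joined to $v$ by a path of at most $b$ edges whose interior vertices are all larger than $v$.*

We use this to scatter an arbitrary vertex set by deleting a set of half its size. The packing argument is in the spirit of [Dvo13].

**Lemma 3.6.** *Let $H$ be $K_r$-minor-free, let $s\ge1$ be an integer, and let $X\subseteq V(H)$. There is $Y\subseteq V(H)$ with $|Y|\le|X|/2$ such that every ball of radius $s$ in $H-Y$ contains at most $9r^2s$ vertices of $X$.*

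*Proof.* Apply Lemma 3.5 with $b=4s$, and let $c=\binom{r-1}{2}(8s+1)$, so that $2c\le9r^2s$. Call a vertex set *heavy* if it induces a connected subgraph of radius at most $s$ and contains more than $2c$ vertices of $X$.

Start with $Y=\emptyset$. While some heavy set is disjoint from $Y$, choose such a set $Z$ whose minimum vertex $v$ is as large as possible, and add $S(v)$ to $Y$. When this stops, no ball of radius $s$ in $H-Y$ is heavy.

We claim that the chosen sets are pairwise disjoint. Suppose $Z'$ is chosen after $Z$ and contains a vertex $x\in Z$. Since $Z'$ was a candidate when $Z$ was chosen, $\min Z'\le v$. Follow a path of at most $2s$ edges in $Z$ from $v$ to $x$, and then a path of at most $2s$ edges in $Z'$ from $x$ to $\min Z'$. Let $w$ be the first vertex of the second path with $w\le v$. Either $w=v$, or all vertices visited between $v$ and $w$ are larger than $v$. In both cases $w\in S(v)\cap Z'$, so $Z'$ could not have been chosen.

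Hence at most $|X|/(2c)$ sets are chosen, and $|Y|\le|X|/2$. ∎

*Proof of Theorem 3.2.* Take the atoms of Lemma 3.4 and contract each of them. This gives a $K_r$-minor-free graph $H$. Let $s=O(\rho\log^2n)$ bound the number of atoms met by a path of length at most $\rho$.

Put $J=\lfloor\log n\rfloor+1$ and $X_J=V(H)$. For $t=J,\dots,1$, let $X_{t-1}$ be the set $Y$ given by Lemma 3.6 for $X=X_t$. The size halves at each step, so $X_0=\emptyset$.

A path of length at most $\rho$ from $v$ that avoids the atoms of $X_{t-1}$ stays in the ball of radius $s$ around the atom of $v$ in $H-X_{t-1}$. That ball contains at most $9r^2s$ atoms of $X_t$. ∎

### 3.2 Proof of Theorem 3.3

We use the shortest path decomposition of [AFGN22]. In each component, take a path decomposition with non-empty bags. Delete a shortest path from a vertex of the first bag to a vertex of the last. This path meets every bag, so the width decreases. Repeating this in every remaining component exhausts the graph in $p+1$ rounds.

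Cut each deleted path greedily into maximal subpaths of length at most $1$. These are the atoms, and $X_t$ consists of those deleted in round $t$.

A path from $v$ that avoids the earlier rounds stays in one component of round $t$. The path $P$ deleted from that component is a shortest path in it. So the vertices of $P$ within distance $\rho$ of $v$ in the component lie on a subpath of length at most $2\rho$. The first vertices of consecutive atoms are more than $1$ apart along $P$. Hence this subpath meets at most $2\rho+2\le4\rho$ atoms. ∎

## 4 Shortcut Partitions from Layerings

This section proves our main technical result.

**Theorem 4.1.** *Let $J,N\ge2$, and let $G$ be a $(J,N)$-layered graph whose edges have length at most $1$. Then $G$ has a $(D,h)$-shortcut partition at scale $1$ with*
$$D=O\big(\log^2J\cdot\log^2(JN)\big),\qquad h=O\big(\log J\cdot\log^2(JN)\big).$$

### 4.1 The Algorithm

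**Parameters.** Let $q=\lfloor\log J\rfloor+1$. For a positive integer $\tau$, set
$$a=q(\tau+1),\quad \Lambda=12a+10,\quad B=4\Lambda,\quad R=B\tau,\quad \rho=7Rq,\quad M=JN\rho .$$
Since $M=O(JNq^2\tau^2)$, we can fix $\tau=O(\log(JN))$ such that
$$\tau\ge6\ln M+6. \tag{1}$$
Take atoms and families $X_1,\dots,X_J$ for this value of $\rho$. Fix a vertex in each atom, called its *center*.

**The schedule.** The algorithm runs in rounds $t=1,\dots,J$. Let $\mathrm{low}(t)$ be the largest power of $2$ dividing $t$. The *window* of round $t$ is the integer interval $W_t=(t-\mathrm{low}(t),\,t]$.

A cluster is *active* in round $t$ if it was born in a round of $W_t$. Only active clusters gain vertices, and no cluster ever loses one. The following facts are immediate from binary notation.

- **(W1)** Each round lies in at most $q$ windows. So each cluster is active in at most $q$ rounds.
- **(W2)** The interval $(0,t]$ is the disjoint union of at most $q$ windows $W_{t'}$, where $t'$ starts at $t$ and repeatedly loses its lowest set bit. For each such $t'<t$, the clusters born in $W_{t'}$ are inactive in rounds $t'+1,\dots,t$.
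- **(W3)** We have $W_t\subseteq W_{t+\mathrm{low}(t)}$. If $t<t'<t+\mathrm{low}(t)$, then $\mathrm{low}(t')<\mathrm{low}(t)$.

Initially there are no clusters. Let $U_t$ be the set of vertices that are unclustered at the start of round $t$. During round $t$, we call the vertices outside $U_t$ *old*.

---

**Algorithm 1: Round $t$**

1. **Links and sources.** Consider each pair of active clusters joined by a path of length at most $\Lambda$ whose interior is non-empty and lies in $U_t$. Fix one such path, and call its interior a *link*. Place a source at the first vertex of the link, owned by the cluster in which the path starts. Also place a source at the center of every atom of $X_t$ contained in $U_t$; these centers are the *seeds*. Choose the shifts by Lemma 4.2. Winners and deficits refer to $G[U_t]$.

2. **Thin growth.** For each vertex $y$ that is a seed or lies on a link, take a shortest path in $G[U_t]$ from the location of its winner to $y$. The vertices of these paths are called *thin*. Each thin vertex joins the cluster that owns its winner. If a source placed for a seed wins a thin vertex, it owns a new cluster, born in round $t$ from that seed.

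3. **Thick growth.** Consider all unclustered vertices that can be reached from an active cluster by a path of length at most $1$ through unclustered vertices. They simultaneously join their nearest active clusters, along a shortest path forest.

4. **Arms.** While there is a path of length at most $3$, with unclustered interior, from an active cluster $K$ to any cluster $K'$ with $\mathrm{hop}(K,K')>\tau+2$, add its interior to $K$. We call this interior an *arm* with *target* $K'$.

5. **Rounding.** In every partly clustered atom, each unclustered vertex joins the cluster of the nearest clustered vertex, along a shortest path forest inside the atom.

---

By Lemma 2.4(b), all vertices of a path in Step 2 have the same winner. Hence clusters stay connected, and a new cluster contains its seed. Step 4 terminates because every arm is non-empty.

By Step 5, each $U_t$ is a union of atoms. So the atoms handled in Step 5 lie in $U_t$, and that step enlarges only active clusters. All seeds are thin, so after round $t$ every atom of $X_t$ is clustered. In particular, after round $J$ the clusters partition $V$.

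Clusters only grow, so hop distances never increase. Call a family of clusters *sparse* if it can be split into at most $\tau+1$ classes, such that any two clusters in one class have hop distance at most $\tau+1$. A sparse family stays sparse.

### 4.2 Analysis of One Round

We prove Lemmas 4.2–4.5 together by induction on $t$. So we may assume Lemma 4.5 for all earlier rounds. By its part (b) and (W1), at the start of round $t$ every vertex of a cluster is within distance $2Rq$ of the cluster's seed, measured inside the cluster.

**Lemma 4.2.** *There are shifts in $[0,R]$ such that, at the location of every source, at most $\tau$ sources have deficit at most $B$.*

*Proof.* We first show that at most $M^2$ sources lie within $d_{U_t}$-distance $4R$ of any $v\in U_t$.

Suppose a cluster born in round $t'<t$ can be reached from $v$ by a path of length at most $5R$ through $U_t$. Continue this path inside the cluster to its seed. The result has length at most $5R+2Rq\le\rho$. It lies in $U_{t'}$, so it avoids the atoms of $X_1\cup\dots\cup X_{t'-1}$. By Definition 3.1, there are at most $N\rho$ such clusters for each $t'$, and hence at most $M$ in all.

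If the source of a link is within distance $4R$ of $v$, then both clusters of that link are among these, because $\Lambda\le R$. This accounts for at most $M^2/2$ sources. Definition 3.1 also bounds the number of seeds within distance $4R$ of $v$ by $N\rho\le M^2/2$.

Now draw the shifts independently from the exponential distribution of mean $B$. For a source $\sigma$, let $I_\sigma$ be the set of sources within distance $R+B$ of $z_\sigma$. Let $\mathcal E_\sigma$ be the event that $\delta_\sigma>R$, or that more than $\tau$ sources of $I_\sigma$ score within $B$ of the best score in $I_\sigma$ at $z_\sigma$. By Lemma 2.5 applied to $I_\sigma$,
$$\Pr[\mathcal E_\sigma]\le e^{-\tau}+e^{-\tau/3}\le2e^{-\tau/3}.$$
Two events share a variable only if their locations are within distance $2(R+B)\le4R$. So each event depends on fewer than $M^2$ others. By (1), $e\cdot2e^{-\tau/3}M^2\le1$, and the Local Lemma gives shifts for which no $\mathcal E_\sigma$ occurs.

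For these shifts, the best score at $z_\sigma$ is non-negative, and sources outside $I_\sigma$ score less than $-B$ there. The lemma follows. ∎

**Lemma 4.3.** *Let $v\in U_t$. Consider the clusters that gain, in Steps 2 and 3, a vertex within $d_{U_t}$-distance $6a+4$ of $v$. At the end of Step 3 they form a sparse family.*

*Proof.* A vertex added in Step 3 is joined to a thin or old vertex of its cluster by a path of length at most $1$ through $U_t$. Since $6a+5=\Lambda/2$, each cluster under consideration is of one of two kinds:

1. it has a thin vertex within $d_{U_t}$-distance $\Lambda/2$ of $v$; or
2. it has an old vertex that can be reached from $v$ by a path of length at most $\Lambda/2$ through $U_t$.

*There are at most $\tau$ clusters of the first kind.* Fix a thin vertex $x$ within distance $\Lambda/2$ of $v$. It lies on the path taken in Step 2 for some vertex $y$, and $y$ is within distance $\Lambda$ of the location $z$ of some source. Let $\sigma'$ be the winner of any thin vertex within distance $\Lambda/2$ of $v$. By Lemma 2.4,
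$$\mathrm{def}_{\sigma'}(z)\le\mathrm{def}_{\sigma'}(y)+2\Lambda\le\mathrm{def}_{\sigma'}(x)+2\Lambda\le4\Lambda=B .$$
By Lemma 4.2, there are at most $\tau$ such sources $\sigma'$. We put each cluster of the first kind in a class of its own.

*The remaining clusters form one class.* Any two of them are of the second kind, so they received a link in Step 1. The winner of any vertex of that link has deficit at most $2\Lambda$ at the first vertex of the link. So the link, all of whose vertices are thin, meets at most $\tau$ clusters. The two clusters therefore have hop distance at most $\tau+1$. ∎

We now bound the cascade in Step 4. All edges have length at most $1$, so after Step 3 no old vertex of an active cluster has an unclustered neighbor. Hence the path defining an arm starts either at a vertex added in Step 2 or 3, or at a vertex of an earlier arm. In the first case the arm has *depth* $1$. In the second, its depth is one more than that of the earlier arm.

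**Lemma 4.4.** *Every arm has depth at most $a$.*

*Proof.* Otherwise, consider the first arm of depth $a+1$. It ends a chain of $a+1$ arms, each starting from the preceding one, and all added to the same cluster $K$. Let $v$ be the first vertex of the first arm in this chain.

For the $i$-th arm, let $K_i$ be its target, and let $y_i\in K_i$ be the end of its defining path. Following the chain gives a path from $v$ to $y_i$ of length at most $3a+3$. All vertices of this path other than $y_i$ lie in $U_t$. Moreover, $y_i$ has a neighbor that was still unclustered after Step 3.

Group the targets by the window of (W2) in which they were born. We claim that each group is sparse at the end of Step 3.

*The window $W_t$.* Here $K_i$ is active, so $y_i$ is not old. It was added in Step 2 or 3, or in an arm of depth at most $a$. So in Steps 2 and 3, $K_i$ gained a vertex within $d_{U_t}$-distance $(3a+3)+3a$ of $v$. Lemma 4.3 applies.

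*A window $W_{t'}$ with $t'<t$.* Here $K_i$ was active in round $t'$ and has not changed since. As $y_i$ had an unclustered neighbor at the end of round $t'$, Lemma 4.5(a) shows that $y_i$ was clustered in round $t'$. The path from $v$ to $y_i$ therefore lies in $U_{t'}$. Lemma 4.5(c) for round $t'$ applies.

There are at most $q$ groups, so the targets fall into at most $q(\tau+1)=a$ classes. Hence $\mathrm{hop}(K_i,K_j)\le\tau+1$ for some $i<j$, already at the end of Step 3. Once the $i$-th arm is added, $K$ is adjacent to $K_i$, and so $\mathrm{hop}(K,K_j)\le\tau+2$. Then the $j$-th arm would not have been added, a contradiction. ∎

**Lemma 4.5.** *At the end of round $t$, the following hold.*

*(a) If a path of length at most $1$ starts at an old vertex of an active cluster and otherwise lies in $U_t$, then all its vertices are clustered.*

*(b) Every vertex clustered in round $t$ is within distance $2R$, inside its cluster, of the seed or of an old vertex of that cluster.*

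*(c) For every $v\in U_t$, the clusters that gain in round $t$ a vertex within $d_{U_t}$-distance $3a+3$ of $v$ form a sparse family.*

*(d) If an active cluster and another cluster are joined by a path of length at most $1$ with unclustered interior, then their hop distance is at most $\tau+2$.*

*Proof.* (a) Take a vertex of the path that is unclustered after Step 2. The last clustered vertex before it on the path belongs to an active cluster. So the vertex is clustered in Step 3.

(b) A seed or link vertex is within distance $\Lambda$ of some source, so its winner is located within distance $R+\Lambda$ of it. That location is the seed of the owning cluster, or is adjacent to an old vertex of it. Steps 3, 4 and 5 add at most $1$, $3a$ and $1$ to the distance, by Lemma 4.4. The total is $R+\Lambda+3a+3\le2R$.

(c) A vertex added in Step 4 or 5 is within $d_{U_t}$-distance $3a+1$ of a vertex added to the same cluster in Step 2 or 3. Now apply Lemma 4.3.

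(d) If an end of the path was clustered in Step 5, extend the path from that end along the forest of Step 5. We obtain a walk of length at most $3$ between the same two clusters. At the end of Step 4, its ends were clustered and its interior was not. The claim follows from the stopping condition of Step 4. ∎

This completes the induction. We record one consequence.

**Corollary 4.6.** *Let $Q$ be a path of length at most $1$ in $G[U_t]$ whose ends are both clustered in round $t$. Then the clusters of its ends have hop distance at most $2(\tau+2)^2$.*

*Proof.* List, in order, the vertices of $Q$ that are clustered in round $t$. By Lemma 4.5(c), their clusters fall into at most $\tau+1$ classes. By Lemma 4.5(d), the clusters of consecutive vertices in the list have hop distance at most $\tau+2$.

Start at the first vertex. Jump to the last vertex of the list whose cluster is in the same class, step to the next vertex of the list, and repeat. No class is used twice, so the total is at most $(\tau+1)^2+\tau(\tau+2)$ hops. ∎

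### 4.3 Proof of Theorem 4.1

By Lemma 4.5(b) and (W1), every cluster has diameter at most $4Rq=O(q^2\tau^2)$.

Let the *time* of a vertex be the round in which it is clustered. Consider a path of length at most $1$, and let $z$ be a vertex of minimum time on it. It suffices to bound the hop distance from the cluster of either end $u$ to the cluster of $z$.

Walk from $u$ to $z$, and let $t_1>t_2>\dots>t_m$ be the successive values of the smallest time seen so far. Let $x_j$ be the first vertex of time $t_j$. For $j<m$, let $y_j$ be the last vertex of time $t_j$ before $x_{j+1}$. Let $y_m=z$. Note that $x_1=u$, and that every vertex before $x_{j+1}$ has time at least $t_j$.

The subpath from $x_j$ to $y_j$ lies in $U_{t_j}$, so it costs at most $2(\tau+2)^2$ hops by Corollary 4.6. The subpath from $y_j$ to $x_{j+1}$ has unclustered interior at the end of round $t_j$, and the cluster of $y_j$ is active in that round. So it costs at most $\tau+2$ hops by Lemma 4.5(d).

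It remains to bound $m$. Let $2\le j<m$ and $t^*=t_{j+1}+\mathrm{low}(t_{j+1})$. Suppose that $t_j\ge t^*$. Then all vertices before $x_{j+1}$ lie in $U_{t^*}$. The cluster of $x_{j+1}$ was active in round $t_{j+1}$, so by (W3) it is active in round $t^*$. By Lemma 4.5(a), $u$ is clustered in round $t^*$. This contradicts $t_1>t_j\ge t^*$.

Thus $t_{j+1}<t_j<t^*$, and (W3) gives $\mathrm{low}(t_j)<\mathrm{low}(t_{j+1})$. So $\mathrm{low}(t_2),\dots,\mathrm{low}(t_m)$ are distinct powers of $2$, each at most $J$, and $m\le q+1$. The hop distance is $O(q\tau^2)$, as required. ∎

## 5 Minor Construction from Shortcut Partitions

The reduction below follows the scheme of [Fil20, CCL+24]. We prove it in full, since we need its dependence on the parameters.

**Theorem 5.1.** *Let $D,h\ge1$, with $h$ an integer. Suppose that every induced subgraph of $G$ has a $(D,h)$-shortcut partition at every scale. Then for every terminal set $T$, the graph $G$ has an $(O(h^4D^2),0)$-DAM.*

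### 5.1 Proof of Theorem 5.1

We may assume that $G$ is connected. Let $\xi=2h(D+1)$, let $\Delta_0>0$ be smaller than every edge length, and let $\Delta_i=\xi^i\Delta_0$. We build sets $T=A_0\subseteq A_1\subseteq\cdots$, and assign each of their vertices $v$ to a terminal $f(v)$. Every terminal is assigned to itself.

---

**Algorithm 2: Iteration $i\ge1$**

1. Take a $(D,h)$-shortcut partition of $G-A_{i-1}$ at scale $\Delta_i$. Call an edge *short* if its length is at most $\Delta_i$.
2. For $j=1,\dots,h$, consider every cluster not yet assigned that has a short edge to a vertex assigned before this value of $j$ was reached. Assign the whole cluster to the terminal of one such vertex.
3. Let $A_i$ be the set of all vertices assigned so far. Discard the other clusters.

---

The vertices assigned to each terminal form a connected set. Every $v\in A_i$ satisfies
$$d_G(v,f(v))\le\sum_{j\le i}h(D+1)\Delta_j\le\Delta_{i+1}.$$
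Once $\Delta_i$ exceeds every edge length, each iteration assigns a new vertex until none is left.

Let $H$ be the minor obtained by contracting each set $f^{-1}(s)$, and give each edge $ss'$ of $H$ the length $d_G(s,s')$. No terminal distance decreases. Write $\gamma(x,y)=d_H(f(x),f(y))$, which satisfies the triangle inequality. For an edge $xy$ of length at most $\Delta_i$ with both ends in $A_i$,
$$\gamma(x,y)\le3\Delta_{i+1}. \tag{2}$$

**Claim 5.2.** *Suppose a walk of length at most $\Delta_i$ leads from $x\in A_{i-1}$ to $y$, and its interior avoids $A_{i-1}$. Then $y\in A_i$ and $\gamma(x,y)\le3(h+1)\Delta_{i+1}$.*

*Proof.* If the walk has no vertex outside $A_{i-1}$, use (2). Otherwise, its first and last vertices outside $A_{i-1}$ are at distance at most $\Delta_i$ in $G-A_{i-1}$. They are therefore joined by a sequence of at most $h$ clusters of iteration $i$. The first cluster has a short edge to $x$, so all of them are assigned in iteration $i$. Apply (2) to at most $h+1$ short edges. ∎

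In particular, every vertex within distance $\Delta_i$ of $A_{i-1}$ lies in $A_i$.

**Claim 5.3.** *Suppose a path of length at most $\Delta_i$ in $G-A_{i-1}$ leads from $x\in A_i$ to $y$. Then $\gamma(x,y)\le3h(h+1)\Delta_{i+2}$.*

*Proof.* Take a sequence of at most $h$ clusters of iteration $i$ from $x$ to $y$. It yields a walk from $x$ to $y$ of length at most $h(D+1)\Delta_i\le\Delta_{i+1}$. The first cluster is assigned in iteration $i$, and $\gamma$ vanishes inside each cluster assigned in that iteration.

The rest of the walk consists of at most $h$ pieces. Each starts in $A_i$, and its interior avoids $A_i$. Apply Claim 5.2, with $i+1$ in place of $i$, to each piece. ∎

Let $P$ be a shortest path between two terminals. Let $\iota(v)$ be the least $i$ with $v\in A_i$. We traverse $P$ in steps. From a vertex $x$ with $\iota(x)=j$, we move to the first later vertex $y$ such that the subpath from $x$ to $y$ is longer than $\Delta_j$, or $\iota(y)<j$. Such a vertex exists unless $x$ is the end of $P$.

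The step is *long* if its length exceeds $\Delta_j$, and *descending* otherwise. The first step is long.

Consider a long step of length $\lambda$. Let $i$ be least with $\Delta_i\ge\lambda$, so that $i>j$ and $\Delta_i<\xi\lambda$. Both $y$ and its predecessor $y^-$ lie in $A_i$. By (2), $\gamma(y^-,y)\le3\xi^2\lambda$. If $y^-\ne x$, then $j\ge1$, and Claim 5.3 gives
$$\gamma(x,y^-)\le3h(h+1)\Delta_{j+2}\le3h(h+1)\xi^2\lambda .$$

A descending step from a vertex with $\iota=j'$ costs at most $3(h+1)\Delta_{j'+1}$, by Claim 5.2 applied in reverse. Along the run of descending steps that follows our long step, $\iota$ starts at most at $i$ and strictly decreases. So the whole run costs at most $6(h+1)\Delta_{i+1}\le6(h+1)\xi^2\lambda$.

Summing over the long steps, the distortion is $O(h^2\xi^2)=O(h^4D^2)$. ∎

### 5.2 Proofs of Theorems 1.1 and 1.2

To obtain a shortcut partition at scale $\Delta$, we delete the edges longer than $\Delta$ and divide all lengths by $\Delta$. This does not affect paths of length at most $\Delta$, creates no minor, and does not increase the pathwidth.

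*Proof of Theorem 1.1.* By Lemma 2.2, we may replace $G$ by a minor with $n=O(k^4)$ vertices and the same terminal distances. Put $\mu=\log r+\log\log k$. By Theorems 3.2 and 4.1, every induced subgraph has, at every scale, a shortcut partition with
$$D=O(\mu^2(\log\log k)^2),\qquad h=O(\mu^2\log\log k).$$
Theorem 5.1 gives distortion $O(h^4D^2)=O(\mu^{12}(\log\log k)^8)$. ∎

*Proof of Theorem 1.2.* Theorems 3.3 and 4.1 give $D=O(\log^4p)$ and $h=O(\log^3p)$. Apply Theorem 5.1. ∎

**Corollary 5.4.** *Let $r$ and $p$ be sufficiently large. For $\log k\le r\le k$, the worst-case distortion of SPR on $K_r$-minor-free graphs with $k$ terminals is $(\log r)^{\Theta(1)}$. For $k\ge p$, the worst-case distortion on graphs of pathwidth at most $p$ is $(\log p)^{\Theta(1)}$.*

*Proof.* The upper bounds are Theorems 1.1 and 1.2. For the lower bounds, Chen and Tan [CT24] give graphs with $k_0$ terminals and $2k_0$ vertices on which every solution has distortion $\Omega(\sqrt{\log k_0/\log\log k_0})$. Choose $k_0$ to be about $r/3$, respectively $p/3$. Then attach $k-k_0$ new terminals as leaves to one existing terminal.

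The resulting graph is $K_r$-minor-free, respectively has treewidth and pathwidth at most $p$. The new terminals are leaves in every solution, so the lower bound persists. ∎

## 6 Discussion and Open Problems

The main open problem is to remove $\log\log k$ from Theorem 1.1, even for graphs of treewidth $p$. This term arises because the parameters $J$ and $N$ in Theorem 3.2 depend on $\log n$. For pathwidth they do not, which is why Theorem 1.2 is free of it.

We have not optimized the exponents, and we have not analyzed running times. The loss in Theorem 5.1 is particularly large. The lower bounds leave open that the true distortion for $K_r$-minor-free graphs is about $\sqrt{\log r}$, for every $k$.

## Appendix A: Missing Proofs in Section 2

*Proof of Lemma 2.4.* Each score changes by at most $d(u,v)$ between $u$ and $v$, and so does the best score. This gives (a).

For (b), move from $v$ to $u$. The score of $\sigma$ increases by exactly $d(u,v)$, and no other score increases by more. So $\sigma$ still has the best score, and no deficit decreases. A source tied with $\sigma$ at $u$ is also tied with it at $v$, so it comes after $\sigma$ in the fixed order. ∎

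*Proof of Lemma 2.5.* We may assume that there are more than $j$ sources in the component of $v$. Condition on the $(j+1)$-st largest score $x$ at $v$, and on the set of $j$ sources that score more. Their scores are then independent, each conditioned on exceeding $x$.

By memorylessness, each of these scores is at most $x+B$ with probability at most $1-1/e$. If more than $j$ sources have deficit at most $B$, then all $j$ scores are at most $x+B$. This has probability at most $(1-1/e)^j\le e^{-j/3}$. ∎
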